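\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\SL}{\mathbf{SL}_1}
\newcommand{\GL}{\mathbf{GL}_1}
\newcommand{\SU}{\mathbf{SU}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Aff}{\mathbb{A}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Br}{Br}

\title{Rationality and birational classification of norm one groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The group $\SL(A)$ of norm one elements of a central simple algebra $A$ is known to be a rational variety when $A$ has index at most $3$. Baek and Merkurjev recently proved that it is not rational when the index is not square-free. We prove that it is rational in index $6$, over every field. More generally, $\SL(A)$ is birational to the product of an affine space and the norm one groups of the primary components of $A$. In characteristic different from $2$ and $3$, this completes the solution of the rationality problem for all indices of the form $2^i3^j$, and we classify the corresponding varieties up to stable birational equivalence.
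\end{abstract}

\maketitle

\section*{Introduction}

A central simple algebra $A$ of degree $n$ over a field $F$ carries a form of degree $n$ in $n^2$ variables, the reduced norm. The affine hypersurface $\Nrd=1$ is an algebraic group, denoted $\SL(A)$, and every simply connected group of inner type $A_{n-1}$ arises in this way. We write $X\approx Y$ when two varieties are birational over $F$. They are \emph{stably birational} if $X\times\Aff^r\approx Y\times\Aff^s$ for some $r$ and $s$. A variety is \emph{rational} (resp.\ \emph{stably rational}) if it is birational (resp.\ stably birational) to an affine space. The \emph{rationality problem} for norm one groups asks for which $A$ the variety $\SL(A)$ is rational.

Most of the work on this problem has been in the negative direction. Voskresenski\u{\i} identified the group of $R$-equivalence classes of $\SL(A)$ with the reduced Whitehead group $SK_1(A)$ (see \cite[\S 18]{Vos98}), so Platonov's algebras with $SK_1(A)\neq 1$ in \cite{Pla76} have nonrational norm one groups. Suslin conjectured that $SK_1(A)$ becomes nontrivial over some extension of $F$ whenever the index of $A$ is not square-free. Merkurjev proved this in \cite{Mer93} for indices divisible by $4$, and the general case is a recent theorem of Baek and Merkurjev \cite{BM26}.

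In square-free index this obstruction vanishes, by Wang's theorem \cite{Wan50}, and $\SL(A)$ is retract rational (see \cite[Corollary 9.2]{BM26}). Rationality is classical when the index is at most $3$, where it comes down to the rationality of tori of dimension at most $2$. Chernousov and Merkurjev proved the corresponding statement for special unitary groups in \cite{CM98}. We do not know of an earlier example of a division algebra of degree greater than $3$ whose norm one group is rational, or even stably rational.

We show that $\SL(A)$ is rational for every algebra of index $6$ (Theorem \ref{rational}; see also Example \ref{example}), and that special unitary groups of index $6$ are stably rational (Theorem \ref{unitary}). We also determine when two norm one groups are stably birational, provided that the indices are prime to the characteristic and that no prime $p\geq 5$ divides either of them exactly once (Theorem \ref{classification}). The answer resembles Amitsur's theorem \cite{Ami55} on Severi--Brauer varieties: once the primary components of index $2$ and $3$ are discarded, the two algebras must generate the same subgroup of the Brauer group. For algebras of equal degree, other than division algebras of prime power degree, the same condition decides whether the groups are birational. We do not settle the case of a division algebra of prime degree $p\geq 5$. Our results reduce the rationality of $\SL(A)$ in square-free index to that case.

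Reductions to prime power degree are known for some related varieties. They are due to Katsylo \cite{Kat90} and Schofield \cite{Sch92} for the stable rationality of fields of matrix invariants, and to Koll\'ar \cite{Kol25} for the birational classification of Severi--Brauer varieties. The closest antecedent of our construction is the proof by Florence and van Garrel \cite{FvG17} of Klyachko's rationality theorem for certain tori \cite{Kly88}. They write a general element of a tensor product of two commutative algebras as a quotient of elements of two linear subspaces, and we borrow this device.

Here is an outline of the argument. Let $D=A\otimes B$ be a division algebra, with $A$ and $B$ of coprime degrees. A general element of $D$ is a quotient $z^{-1}y$, in an essentially unique way, with $z$ in a fixed $A$-submodule and $y$ in a fixed $B$-submodule of $D$ (Lemma \ref{quotient}). This exhibits $\SL(D)$, birationally, as a torsor under $\SL(A)\times\SL(B)$ over an affine space. The torsor has a rational section because a reduced norm from $D$ is also one from $A$ and from $B$ (Lemma \ref{norms}). In degree $6$ both factors are rational, and hence so is $\SL(D)$. For the classification, the affine space that has been split off leaves enough room to turn stable birational equivalences into birational ones.

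\section{Decomposing norm one groups}

In this section we express the birational class of $\SL(A)$ in terms of the primary components of $A$. The outcome is Proposition \ref{primary}, on which the theorems of \S 3 for inner forms rest. Throughout, algebras are central simple, and a finite-dimensional vector space is identified with the associated affine space. The essential case is that of two factors.

\begin{proposition}\label{product}
Let $A$ and $B$ be division algebras over $F$ of coprime degrees $a$ and $b$. Then
\[
\SL(A\otimes_F B)\approx \SL(A)\times\SL(B)\times\Aff^{(a^2-1)(b^2-1)}.
\]
\end{proposition}

Passing to matrices over a division algebra $D$ only adds an affine factor. Indeed, by the Gauss decomposition, a dense open subset of $\SL(M_m(D))$ is the product of two affine spaces of unipotent triangular matrices and the diagonal subgroup
\[
\{(g_1,\ldots,g_m)\in\GL(D)^m : \Nrd(g_1\cdots g_m)=1\}.
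\]
The map $(g_1,\ldots,g_m)\mapsto(g_1\cdots g_m,g_2,\ldots,g_m)$ identifies the variety of this subgroup with $\SL(D)\times\GL(D)^{m-1}$, and $\GL(D)$ is open in $D$.

For an algebra $A$ and a prime $p$, let $A_p$ be the division algebra that represents the $p$-primary component of $[A]\in\Br(F)$. Then $A$ is a matrix algebra over the division algebra $\bigotimes_p A_p$. Induction on the number of nontrivial factors therefore gives the following.

\begin{proposition}\label{primary}
If $A$ has degree $n$ and $A_p$ has degree $d_p$, then
\[
\SL(A)\approx\Aff^N\times\prod_p\SL(A_p),\qquad N=n^2-1-\sum_p(d_p^2-1).
\]
\end{proposition}

It remains to prove Proposition \ref{product}, for which we need two lemmas. We write $\langle A\rangle$ for the subgroup of the Brauer group generated by $[A]$.

\begin{lemma}\label{norms}
Let $A$ and $B$ be algebras over a field $E$.
\begin{enumerate}
\item If $\langle A\rangle=\langle B\rangle$, then $\ind A=\ind B$ and $\Nrd(A^\times)=\Nrd(B^\times)$.
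\item If $A$ and $B$ have coprime degrees $a$ and $b$, then
\[
\Nrd((A\otimes_E B)^\times)=\Nrd(A^\times)\cap\Nrd(B^\times).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $L$ runs over the finite extensions of $E$ that split $A$, the degrees $[L:E]$ have greatest common divisor $\ind A$, and the groups $N_{L/E}(L^\times)$ generate $\Nrd(A^\times)$ (see \cite[\S\S 2.6 and 4.5]{GS17}). In (1) the two algebras have the same splitting fields, which proves both claims.

In (2) the classes $[A]$ and $[B]$ have coprime orders, so a field that splits $A\otimes B$ splits both factors. This gives the inclusion of the left side in the right side. Conversely, suppose $\lambda=\Nrd_A(u)=\Nrd_B(v)$. Then $u\otimes 1$ and $1\otimes v$ have reduced norms $\lambda^b$ and $\lambda^a$, and $\lambda$ lies in the group that these generate.
\end{proof}

\begin{lemma}\label{quotient}
Let $D$ be a division algebra over an infinite field $F$, and let $Y,Z\subset D$ be subspaces with $\dim Y+\dim Z=\dim D+1$. Let $P\subset\mathbb{P}(Y\oplus Z)$ be the open subset of points $[y:z]$ with $y$ and $z$ invertible, and define
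\[
\varphi\colon P\to\GL(D),\qquad [y:z]\mapsto z^{-1}y.
\]
Then there is a nonempty open subset $\Omega\subset\GL(D)$, stable under multiplication by scalars, such that $\varphi^{-1}(\Omega)\to\Omega$ is an isomorphism.
\end{lemma}

\begin{proof}
For $g\in D$, consider the linear map
\[
\ell_g\colon Z\to D/Y,\qquad z\mapsto zg+Y.
\]
It depends linearly on $g$, and $\dim Z=\dim(D/Y)+1$. Choose a nonzero $g\in D$ for which the rank $\rho$ of $\ell_g$ is as large as possible, and choose a nonzero $z\in\ker\ell_g$. We first show that $\ell_g$ is surjective.

Pick $z_1,\ldots,z_\rho\in Z$ whose images form a basis of the image of $\ell_g$, and let $h\in D$. For $t\in F^\times$ the map $\ell_{g+th}$ has rank at most $\rho$, and it sends $z$ to $t\ell_h(z)$. Hence
\[
\ell_h(z)\wedge\ell_{g+th}(z_1)\wedge\cdots\wedge\ell_{g+th}(z_\rho)=0.
\]
The left side is a polynomial in $t$ and $F$ is infinite, so it vanishes at $t=0$ as well. Thus $\ell_h(z)=zh+Y$ belongs to the image of $\ell_g$ for every $h$. As $D$ is a division algebra, we have $zD=D$, and $\ell_g$ is surjective.

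Over the open subset of $\GL(D)$ on which $\ell_g$ is surjective, the kernels of the maps $\ell_g$ form a line subbundle of the trivial bundle with fiber $Z$. Let $\Omega$ be the smaller open subset on which a local generator $z$ of this line bundle has nonzero reduced norm. It contains the element $g$ chosen above, and it is stable under scalars because $\ell_{cg}=c\ell_g$. The rule $g\mapsto[zg:z]$ defines a section of $\varphi$ over $\Omega$. Conversely, if a point $[y':z']$ of $P$, with values in any commutative local $F$-algebra, maps to a point $g$ of $\Omega$, then $y'=z'g$. So $z'$ lies in the kernel of $\ell_g$, and it generates this kernel because it is invertible. The section is therefore inverse to $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{product}]
We may assume $a,b>1$. Then $F$ is infinite by Wedderburn's theorem. The algebra $D=A\otimes B$ is a division algebra, since $a$ and $b$ are coprime, and we regard $A$ and $B$ as subalgebras of it.

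Choose $r$ with $1\leq r<a^2$ and $rb^2\equiv 1\pmod{a^2}$, and define the integer $s$ by
\[
rb^2+sa^2=a^2b^2+1.
\]
Then $1\leq s<b^2$. Take subspaces $U\subset A$ and $V\subset B$ of dimensions $r-1$ and $s-1$, neither of which contains $1$, and set
\[
Y=B\oplus(U\otimes B),\qquad Z=A\oplus(A\otimes V).
\]
These subspaces of $D$ have dimensions $rb^2$ and $sa^2$, so Lemma \ref{quotient} applies. Let $P$, $\varphi$ and $\Omega$ be as in that lemma.

For $(y,z)\in Y\oplus Z$, denote by $v$ the component of $y$ in $B$, and by $u$ the component of $z$ in $A$. Let $P'\subset P$ be the open subset on which $u$ and $v$ are invertible. On $P'$ we can write, uniquely,
\[
y=y_0v,\quad z=z_0u,\qquad y_0\in 1+U\otimes B,\quad z_0\in 1+A\otimes V.
\]
The pair $(y_0,z_0)$ depends only on $[y:z]$. It ranges over the open subset $S$ of $(1+U\otimes B)\times(1+A\otimes V)$ on which both entries are invertible. This subset contains $(1,1)$, so it is a rational variety of dimension
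\[
(r-1)b^2+(s-1)a^2=(a^2-1)(b^2-1).
\]
Fix integers $i,j$ with $ia+jb=1$. The function $\Nrd_A(u)^i\Nrd_B(v)^j$ is homogeneous of degree $1$ in $(y,z)$. Every point of $P'$ thus has a unique representative with
\begin{equation}\label{normalize}
\Nrd_A(u)^i\Nrd_B(v)^j=1,
\end{equation}
and $P'$ is isomorphic to the subvariety of $S\times\GL(A)\times\GL(B)$ defined by this equation.

In these coordinates, $\varphi$ sends $(y_0,z_0,u,v)$ to $u^{-1}z_0^{-1}y_0v$. Put $c=\Nrd_D(z_0^{-1}y_0)$, which is an invertible function on $S$. Then $X=P'\cap\varphi^{-1}(\SL(D))$ is defined in $P'$ by
\begin{equation}\label{normone}
\Nrd_A(u)^{b}\Nrd_B(v)^{-a}=c.
\end{equation}
Since $ia+jb=1$, the equations \eqref{normalize} and \eqref{normone} together are equivalent to
\begin{equation}\label{torsor}
\Nrd_A(u)=c^{\,j},\qquad \Nrd_B(v)=c^{-i}.
\end{equation}
Hence $X\to S$ is a torsor under $\SL(A)\times\SL(B)$. In particular, $X$ is smooth and geometrically integral. Over the function field $E=F(S)$, the element $c$ is by definition a reduced norm from $D_E$. By Lemma \ref{norms}(2) it is a reduced norm from both $A_E$ and $B_E$, so \eqref{torsor} has a solution over $E$. It follows that
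\[
X\approx S\times\SL(A)\times\SL(B).
\]

Finally, $P'\cap\varphi^{-1}(\Omega)$ is a nonempty open subset of $P$, stable under the maps $[y:z]\mapsto[ty:z]$ for $t\in\Gm$. The morphism $\varphi$ carries it isomorphically onto a nonempty open subset $\Omega'$ of $\GL(D)$ that is stable under scalars. Over an algebraic closure of $F$, every invertible element has a scalar multiple of reduced norm $1$, so $\Omega'$ meets $\SL(D)$. The dense open subset $\Omega'\cap\SL(D)$ of $\SL(D)$ is isomorphic to an open subset of $X$, and we conclude that $\SL(D)\approx X$.
\end{proof}

\section{A criterion for stable birational equivalence}

Proposition \ref{primary} leaves us with the task of comparing the norm one groups of two primary algebras. We show here that, in index at least $p^2$, the stable birational class of such a group carries the same information as the subgroup $\langle A\rangle$.

The sufficient condition comes from a standard fiber product argument (compare the stable birational computations in \cite{CM98}). We state it generally enough to apply to unitary groups later on.

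\begin{lemma}\label{kernels}
Let $H_1,H_2$ be smooth connected linear algebraic groups over $F$, and let $\chi_i\colon H_i\to T$ be surjective homomorphisms to a torus, with smooth connected kernels $G_i$. Suppose that $\chi_1(H_1(E))=\chi_2(H_2(E))$ for every field extension $E/F$. Then $H_1\times G_2\approx H_2\times G_1$.
\end{lemma}

\begin{proof}
The fiber product $H_1\times_TH_2$ is a $G_2$-torsor over $H_1$. The hypothesis, applied to the generic point of $H_1$ with $E=F(H_1)$, says that this torsor has a rational section. So $H_1\times_TH_2\approx H_1\times G_2$, and symmetrically $H_1\times_TH_2\approx H_2\times G_1$.
\end{proof}

For the necessary condition we use two known results. The first is the theorem of Baek and Merkurjev \cite[Theorem 9.1, Corollary 9.2]{BM26}: if $\ind A$ is not divisible by the characteristic, then $\SL(A)$ is retract rational if and only if $\ind A$ is square-free. All that we need to know about retract rationality is that it is a stable birational invariant over infinite fields and that affine spaces have it \cite[Proposition 3.6]{Sal84}.

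The second is the index reduction formula of Blanchet \cite{Bla91} (see also \cite{MPW96}). Let $A$ have degree $n$, and let $E$ be the function field of the variety of right ideals of $A$ of dimension $rn$. Then $\ind A_E=\gcd(r,\ind A)$, and for every algebra $B$ over $F$,
\begin{equation}\label{index}
\ind B_E=\gcd_{1\leq i\leq n}\left(\frac{r}{\gcd(i,r)}\,\ind(B\otimes A^{\otimes i})\right).
\end{equation}
We only use this when $r$ is a prime and $n$ is a power of $r$.

\begin{theorem}\label{criterion}
Let $A$ and $B$ be algebras over $F$.
\begin{enumerate}
\item If $A$ and $B$ have degree $n$ and $\langle A\rangle=\langle B\rangle$, then
\[
\SL(A)\times\Aff^{n^2}\approx\SL(B)\times\Aff^{n^2}.
\]
\item Suppose that the characteristic of $F$ divides neither index, and that $\SL(A)$ and $\SL(B)$ are stably birational. Then $\langle A_p\rangle=\langle B_p\rangle$ for every prime $p$ such that $p^2$ divides $\ind A$ or $\ind B$.
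\end{enumerate}
\end{theorem}

\begin{proof}
For (1), apply Lemma \ref{kernels} to the reduced norms $\GL(A)\to\Gm$ and $\GL(B)\to\Gm$. Their images agree over every extension of $F$, by Lemma \ref{norms}(1).

For (2) we may assume that $F$ is infinite. Fix $p$. We claim that for every field extension $E/F$,
\begin{equation}\label{square}
p^2\mid\ind A_E\quad\Longleftrightarrow\quad p^2\mid\ind B_E.
\end{equation}
Choose a finite extension $E'/E$ of degree prime to $p$ that splits the $q$-primary components of $A_E$ and $B_E$ for all primes $q\neq p$. Then $\ind A_{E'}$ and $\ind B_{E'}$ are the $p$-parts of $\ind A_E$ and $\ind B_E$. The two groups remain stably birational over $E'$, so one is retract rational exactly when the other is. The claim now follows from the theorem of Baek and Merkurjev.

Suppose that $p^2$ divides one of the two indices over $F$, and hence both. Write $\alpha=[A_p]$ and $\beta=[B_p]$, with additive notation in $\Br(F)$. Let $E$ be the function field attached to $A_p$ and $r=p$ as above. Then $\ind\alpha_E=p$, so $\ind\beta_E\leq p$ by \eqref{square}. All the terms in \eqref{index}, applied to $A_p$ and $B_p$, are powers of $p$. One of them is therefore at most $p$, say the term with index $i$. If $p\nmid i$, this means that $\beta+i\alpha=0$, and we are done. If $p\mid i$, it means that $\beta+i\alpha$ has index at most $p$. The same argument applies with $A$ and $B$ exchanged.

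Thus, if $\langle A_p\rangle\neq\langle B_p\rangle$, there are integers $k,k'$ and classes $\delta,\delta'$ of index dividing $p$ such that
\[
\beta=pk\alpha+\delta,\qquad \alpha=pk'\beta+\delta'.
\]
Since $p\delta=0$, substitution gives $(1-p^2kk')\alpha=\delta'$. The coefficient is prime to $p$, so $\alpha$ and $\delta'$ generate the same subgroup. By Lemma \ref{norms}(1), $\ind\alpha$ divides $p$, contrary to our assumption.
\end{proof}

\section{Rationality and classification}

We now apply the two preceding sections. Recall that a connected reductive group of absolute rank at most $2$ is rational over any field. Indeed, it is birational to its generic maximal torus over the variety of maximal tori. That variety is rational \cite[Expos\'e XIV, Th\'eor\`eme 6.1]{SGA3}, and so is every torus of dimension at most $2$ \cite[\S 4.9]{Vos98}. In particular, $\SL(A)$ is rational when $A$ has degree at most $3$.

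\begin{theorem}\label{rational}
Let $A$ be a central simple algebra over an arbitrary field $F$. If $\ind A$ divides $6$, then $\SL(A)$ is rational over $F$. Consequently, if $\ind A$ has the form $2^i3^j$ and is not divisible by the characteristic, then the following are equivalent:
\begin{enumerate}
\item $\SL(A)$ is rational;
\item $\SL(A)$ is stably rational;
\item $\ind A$ divides $6$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $\ind A$ divides $6$, then every $A_p$ has degree at most $3$, so every factor in Proposition \ref{primary} is rational. This proves the first statement and $(3)\Rightarrow(1)$. The implication $(1)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(3)$ follows from the theorem of Baek and Merkurjev.
\end{proof}

\begin{remark}
By the same proof, if the norm one groups of all division algebras of prime degree over $F$ are rational (resp.\ stably rational), then so are those of all algebras of square-free index over $F$.
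\end{remark}

To state the classification, let $A^\flat$ denote the tensor product of those $A_p$ whose degree is at least $4$.

\begin{theorem}\label{classification}
Let $A$ and $B$ be central simple algebras over $F$.
\begin{enumerate}
\item If $\langle A^\flat\rangle=\langle B^\flat\rangle$, then $\SL(A)$ and $\SL(B)$ are stably birational. They are birational if, in addition, $\deg A=\deg B$ and $A$ is not a division algebra of prime power degree.
\item Suppose that the characteristic of $F$ divides neither index, and that no prime $p\geq 5$ divides either index exactly once. If $\SL(A)$ and $\SL(B)$ are stably birational, then $\langle A^\flat\rangle=\langle B^\flat\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume $\langle A^\flat\rangle=\langle B^\flat\rangle$, and let $I$ be the set of primes dividing the order of this group. For $p\in I$ we have $\langle A_p\rangle=\langle B_p\rangle$, so $A_p$ and $B_p$ have the same degree $d_p$. For $p\notin I$ both have degree at most $3$. By Proposition \ref{primary},
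\[
\SL(A)\approx\Aff^M\times\prod_{p\in I}\SL(A_p),\qquad
\SL(B)\approx\Aff^{M'}\times\prod_{p\in I}\SL(B_p)
\]
for some $M$ and $M'$. Theorem \ref{criterion}(1) shows that the two sides are stably birational.

Now suppose that both algebras have degree $n$, so that $M=M'$, and that $A$ is not a division algebra of prime power degree. For $p\in I$, the integer $m=n/d_p$ is then at least $2$. It is divisible by the product of the $d_q$ with $q\in I\setminus\{p\}$, so the sum of the corresponding numbers $d_q^2-1$ is at most $m^2-1$. Hence
\[
M=n^2-1-\sum_{q\in I}(d_q^2-1)\geq(d_p^2-1)(m^2-1)\geq 3(d_p^2-1)\geq d_p^2.
\]
By Theorem \ref{criterion}(1), $\Aff^M\times\SL(A_p)\approx\Aff^M\times\SL(B_p)$ for every $p\in I$. Replacing the factors one at a time, we obtain $\SL(A)\approx\SL(B)$.

Under the hypotheses of (2), if $A_p$ or $B_p$ has degree at least $4$, then that degree is divisible by $p^2$. Theorem \ref{criterion}(2) gives $\langle A_p\rangle=\langle B_p\rangle$ for every such $p$, and in particular the two degrees are equal. Therefore $\langle A^\flat\rangle=\langle B^\flat\rangle$.
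\end{proof}

We turn to outer forms. Let $K/F$ be a separable quadratic field extension, and let $A$ be a central simple $K$-algebra with a unitary $K/F$-involution $\tau$. Chernousov and Merkurjev proved in \cite{CM98} that the stable birational class of the $F$-group $\SU(A,\tau)$ depends only on $[A]\in\Br(K)$, and that this group is rational if $\ind A\leq 3$.

\begin{theorem}\label{unitary}
Suppose $\operatorname{char}F\neq 2$. If $\ind A$ divides $6$, then $\SU(A,\tau)$ is stably rational over $F$. In particular, every simply connected group of type $A_5$ over $F$ is stably rational.
\end{theorem}

\begin{proof}
Write $R$ for Weil restriction from $K$ to $F$, and put $T=R(\Gm)/\Gm$. Let $\Sigma(A)$ be the kernel of the homomorphism $R(\GL(A))\to T$ induced by the reduced norm. It is an extension of $\Gm$ by $R(\SL(A))$, so it is smooth and connected.

Consider the special unitary group of the hyperbolic hermitian form on $A^2$. Its diagonal elements are the matrices $\operatorname{diag}(g,\tau(g)^{-1})$ with $g\in\Sigma(A)$. They form a Levi subgroup of a parabolic subgroup, so the big cell shows that this special unitary group is birational to the product of $\Sigma(A)$ and an affine space. By the first of the two results just quoted, $\SU(A,\tau)$ is stably birational to $\Sigma(A)$.

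We may thus assume that $A=A_2\otimes_K A_3$ is a division algebra of degree $6$. A unitary $K/F$-involution exists exactly when the corestriction of the Brauer class vanishes \cite[Theorem 3.1]{KMRT98}, so $A_2$ and $A_3$ admit such involutions. By the second quoted result and the previous paragraph, $\Sigma(A_2)$ and $\Sigma(A_3)$ are stably rational.

Define the $K$-group
\[
W=\{(u,v)\in\GL(A_2)\times\GL(A_3):\Nrd(u)=\Nrd(v)\}.
\]
The function $\Nrd(v)/\Nrd(u)$ is homogeneous of degree $1$, so $W$ is isomorphic to an open subset of $\mathbb{P}(A_2\oplus A_3)$. Hence $R(W)$ is rational over $F$. The common reduced norm induces a surjective homomorphism $R(W)\to T$. Its kernel $W_0$ is an extension of $\Gm$ by $R(\SL(A_2)\times\SL(A_3))$, and so is smooth and connected.

For a field extension $E/F$, apply Lemma \ref{norms}(2) to each field factor of $K\otimes_FE$. It shows that the $E$-points of $R(\GL(A))$ and of $R(W)$ have the same image in $T(E)$. By Lemma \ref{kernels}, $\Sigma(A)$ is stably birational to $W_0$. On the other hand, $(u,v,t)\mapsto(tu,tv)$ is an isomorphism
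\[
W_0\times\Gm\to\Sigma(A_2)\times\Sigma(A_3).
\]
So $W_0$ is stably rational, and the first assertion follows. A simply connected group of type $A_5$ is of the form $\SL(A)$ or $\SU(A,\tau)$ with $A$ of degree $6$ \cite[Theorem 26.9]{KMRT98}. Together with Theorem \ref{rational}, this gives the second assertion.
\end{proof}

We end with some algebras over the rational numbers to which the theorems apply.

\begin{example}\label{example}
For an odd prime $\ell$, let $D(n,\ell)$ be the division algebra of degree $n$ over $\mathbb{Q}$ with local invariants $1/n$ at $2$, $-1/n$ at $\ell$, and $0$ elsewhere.

The group $\SL(D(6,3))$ is an anisotropic group whose underlying variety is a sextic hypersurface in $\Aff^{36}$. It is rational over $\mathbb{Q}$ by Theorem \ref{rational}. Explicitly, write $D(6,3)=C\otimes Q$ with $C$ of degree $3$ and $Q$ a quaternion algebra. In the proof of Proposition \ref{product} we have $r=7$ and $s=1$. A general element is then $z^{-1}y$, with $z\in C$ and with $y$ in a fixed $Q$-submodule of rank $7$, and
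\[
\SL(D(6,3))\approx\SL(C)\times\SL(Q)\times\Aff^{24}\approx\Aff^{35}.
\]

In degree $12$, put $A_{\ell,m}=D(4,\ell)\otimes D(3,m)$ for odd primes $\ell$ and $m$. None of the groups $\SL(A_{\ell,m})$ is stably rational. Since $A_{\ell,m}^\flat=D(4,\ell)$, Theorem \ref{classification} shows that $\SL(A_{\ell,m})$ and $\SL(A_{\ell',m'})$ are birational when $\ell=\ell'$, whatever $m$ and $m'$ are, and that they are not even stably birational when $\ell\neq\ell'$.
\end{example}

\begin{thebibliography}{KMRT98}

\bibitem[Ami55]{Ami55} S.~A. Amitsur, \emph{Generic splitting fields of central simple algebras}, Ann. of Math. (2) \textbf{62} (1955), 8--43.

\bibitem[BM26]{BM26} S.~Baek and A.~Merkurjev, \emph{Suslin's conjecture on the group $SK_1$ of a central simple algebra}, preprint (2026), arXiv:2612.28954.

\bibitem[Bla91]{Bla91} A.~Blanchet, \emph{Function fields of generalized Brauer--Severi varieties}, Comm. Algebra \textbf{19} (1991), 97--118.

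\bibitem[CM98]{CM98} V.~Chernousov and A.~Merkurjev, \emph{$R$-equivalence and special unitary groups}, J. Algebra \textbf{209} (1998), 175--198.

\bibitem[FvG17]{FvG17} M.~Florence and M.~van Garrel, \emph{A constructive approach to a conjecture by Voskresenskii}, Selecta Math. (N.S.) \textbf{23} (2017), 2101--2109.

\bibitem[GS17]{GS17} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, second edition, Cambridge University Press, 2017.

\bibitem[Kat90]{Kat90} P.~I. Katsylo, \emph{Stable rationality of fields of invariants of linear representations of the groups $PSL_6$ and $PSL_{12}$}, Math. Notes \textbf{48} (1990), 751--753.

\bibitem[Kly88]{Kly88} A.~A. Klyachko, \emph{On the rationality of tori with a cyclic splitting field} (Russian), in Arithmetic and geometry of varieties, Kuibyshev, 1988, 73--78.

\bibitem[KMRT98]{KMRT98} M.-A. Knus, A.~Merkurjev, M.~Rost and J.-P. Tignol, \emph{The book of involutions}, American Mathematical Society, 1998.

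\bibitem[Kol25]{Kol25} J.~Koll\'ar, \emph{Birational equivalence of Severi--Brauer varieties}, preprint (2025).

\bibitem[Mer93]{Mer93} A.~S. Merkurjev, \emph{Generic element in $SK_1$ for simple algebras}, $K$-Theory \textbf{7} (1993), 1--3.

\bibitem[MPW96]{MPW96} A.~S. Merkurjev, I.~A. Panin and A.~R. Wadsworth, \emph{Index reduction formulas for twisted flag varieties, I}, $K$-Theory \textbf{10} (1996), 517--596.

\bibitem[Pla76]{Pla76} V.~P. Platonov, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 227--261.

\bibitem[Sal84]{Sal84} D.~J. Saltman, \emph{Retract rational fields and cyclic Galois extensions}, Israel J. Math. \textbf{47} (1984), 165--215.

\bibitem[Sch92]{Sch92} A.~Schofield, \emph{Matrix invariants of composite size}, J. Algebra \textbf{147} (1992), 345--349.

\bibitem[SGA3]{SGA3} M.~Demazure and A.~Grothendieck, \emph{Sch\'emas en groupes II}, Lecture Notes in Mathematics, vol.~152, Springer, 1970.

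\bibitem[Vos98]{Vos98} V.~E. Voskresenski\u{\i}, \emph{Algebraic groups and their birational invariants}, Translations of Mathematical Monographs, vol.~179, American Mathematical Society, 1998.

\bibitem[Wan50]{Wan50} S.~Wang, \emph{On the commutator group of a simple algebra}, Amer. J. Math. \textbf{72} (1950), 323--334.

\end{thebibliography}

\end{document}
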